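\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\LL}{{\mathbb L}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\bT}{{\mathbf T}}
\newcommand{\bU}{{\mathbf U}}
\newcommand{\bX}{{\mathbf X}}
\newcommand{\bY}{{\mathbf Y}}
\newcommand{\ol}{\overline}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\isom}{\simeq}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
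\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\begin{document}

\title[The Grothendieck ring in bounded dimension]
{Equality in the Grothendieck ring of varieties is not witnessed
in bounded dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{The Grothendieck ring in bounded dimension}
\label{statement}

Throughout, $k$ is a field of characteristic zero, and varieties are
reduced separated schemes of finite type.
We write $K_0(\V_k)$ for the Grothendieck ring of $k$-varieties,
and $\LL$ for the class of $\Aff^1$.
If in its definition one admits only generators and relations of
dimension at most $N$, one obtains a group $K_0(\V_k^{\le N})$,
and $K_0(\V_k)$ is the direct limit of these groups.
Concretely, $[X]=[X']$ in $K_0(\V_k)$ if and only if there is a
variety $W$ such that $X \sqcup W$ and $X' \sqcup W$ can be cut into
isomorphic locally closed pieces.
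The equality holds in $K_0(\V_k^{\le N})$ if and only if $W$ can be
chosen of dimension at most $N$.

How large must $W$ be?
We show that its dimension cannot be bounded in terms of the
dimensions of $X$ and $X'$.

\begin{theorem}
\label{main}
Let $k$ be a Hilbertian field of characteristic zero, such as a number
field or $\C(t)$.
For every $N \ge 3$ there are finite \'etale $k$-schemes $S$ and $S'$
such that the threefolds
$$X = S \times \Aff^1 \times \Gm^2 \qquad\text{and}\qquad
  X' = S' \times \Aff^1 \times \Gm^2$$
have the same class in $K_0(\V_k)$, while $[X]-[X']$ has infinite
order in $K_0(\V_k^{\le N})$.
\end{theorem}

Zakharevich~\cite{zakharevich} filtered the $K$-theory spectrum of
varieties by dimension.
The resulting spectral sequence computes the associated graded group of
$K_0(\V_k)$ from birational classes and their automorphism groups.

\begin{corollary}
\label{spectral}
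Over such a field, Zakharevich's spectral sequence does not degenerate
at any finite page.
For infinitely many $r$, there is a nonzero differential $d_r$ into one
of the four terms $E^r_{0,0},\dots,E^r_{0,3}$.
\end{corollary}

Poonen~\cite{poonen} found zerodivisors in $K_0(\V_k)$ by turning an
isomorphism of modules into an isomorphism of abelian varieties.
Larsen and Lunts~\cite{larsen-lunts} asked whether $W$ can always be
taken to be empty, and Borisov~\cite{borisov} showed that it cannot.
Lin and Shinder~\cite{lin-shinder}, building in part
on~\cite{hassett-lai}, obtained small examples from the exceptional
loci of a Cremona transformation and of its inverse.
For those examples one extra dimension suffices.
To prove Theorem~\ref{main} we need invariants that exist on
$K_0(\V_k^{\le N})$, for $N$ as large as we like, but not on $K_0(\V_k)$.
They come from the next theorem.
Call a finite Galois extension {\em $d$-large} if its Galois group has
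no proper subgroup of index at most $d$.

\begin{theorem}
\label{cancel}
For every $n$ there is an integer $d$ with the following property.
Let $k$ be a field of characteristic zero, let $E/k$ be $d$-large, and
let $\phi$ be a birational automorphism of a normal projective integral
$k$-variety of dimension at most $n$.
Then $\phi$ and $\phi^{-1}$ contract the same number of prime divisors
that become reducible over $E$.
\end{theorem}

The closest earlier result is due to Lin, Shinder and
Zimmermann~\cite{lsz}.
They proved that on a surface the centers blown up by $\phi$ and by
$\phi^{-1}$ always match, using the absence of Gassmann triples of
small degree.
The difference of the two numbers in Theorem~\ref{cancel} is a
specialization of the invariant $c(\phi)$ of~\cite{lsz,lin-shinder}.

\begin{rem}
Our invariants need large Galois groups, and we do not know whether the
dimension of $W$ is also unbounded when $k$ is algebraically closed.
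The integer $d$ comes from Birkar's boundedness theorems and is not
made explicit.
\end{rem}

\section{Tori and \'etale schemes}
\label{tori}

If $E/k$ is finite Galois with group $G$, we identify finite $G$-sets
with finite \'etale $k$-schemes split by $E$.

\begin{proposition}
\label{relation}
Let $k$ be Hilbertian, and let $d \ge 1$.
There exist a $d$-large extension $E/k$ and finite $\Gal(E/k)$-sets
$S$ and $S'$, with the same number of orbits but different numbers of
fixed points, such that
$$([S]-[S'])\, \LL(\LL-1)^2 = 0 \quad\text{in } K_0(\V_k).$$
\end{proposition}

The plan is to apply Poonen's device to tori: isomorphisms of Galois
lattices give isomorphisms of tori, and hence polynomial relations for
$\LL$.
When $E/k$ is $d$-large, the tori that we use have large dimension.
But the resulting polynomials have a greatest common divisor of degree
at most $3$.

Let $I(E/k) \subseteq K_0(\V_k)$ be the subgroup generated by the
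varieties admitting a morphism to $\Spec k'$ for some field $k'$ with
$k \subsetneq k' \subseteq E$.
It is an ideal, and it contains the class of any variety that maps to
a $G$-set without fixed points.
Congruences in this section are modulo $I(E/k)$.
Define the ideal
$$\fa(E/k) := \{\, P \in \Z[q] : P(\LL) \in I(E/k) \,\}.$$
It can only grow when $E$ is enlarged.
The next lemma is a crude form of the formulas for powers and
quasi-split tori in~\cite{rokaeus,bergh}.

\begin{lemma}
\label{weil}
Let $k \subseteq k' \subseteq E$ and $n=[k':k]$.
Weil restriction of quasi-projective varieties induces a ring
homomorphism
$$K_0(\V_{k'})/I(E/k') \longrightarrow K_0(\V_k)/I(E/k)$$
sending $\LL$ to $\LL^n$.
In particular, $P(q) \in \fa(E/k')$ implies $P(q^n) \in \fa(E/k)$.
\end{lemma}

\begin{proof}
Over $E$, the variety $\Res_{k'/k} X$ is the product of the conjugates
$X^\sigma$, indexed by the transitive $G$-set $\Hom_k(k',E)$.
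Given a closed subvariety $Z \subseteq X$, attach to a point
$(x_\sigma)$ the set $J=\{\sigma : x_\sigma \in Z^\sigma\}$.
The loci $\#J=0$ and $\#J=n$ are $\Res(X-Z)$ and $\Res Z$.
For $0<j<n$, the locus $\#J=j$ is a locally closed $k$-subvariety on
which $J$ is locally constant.
It therefore maps to the $G$-set of $j$-element subsets, which has no
fixed point.
Thus $\Res$ is additive modulo $I(E/k)$.
It also respects products, and $\Res \Aff^1 = \Aff^n$.
Finally, if $X$ maps to $\Spec k''$ with $k' \subsetneq k'' \subseteq E$,
then $\Res X$ maps to $\Res \Spec k''$, which is an \'etale scheme
split by $E$ with no $k$-point.
\end{proof}

\begin{lemma}
\label{hexagon}
Let $T$ be a $2$-dimensional $k$-torus split by $E$.
If some element of $G$ acts on its cocharacter lattice with order $6$,
then $[T] \equiv \LL^2-\LL+1$.
\end{lemma}

\begin{proof}
For a $G$-invariant inner product the lattice is hexagonal.
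Its six shortest vectors span a $G$-stable fan, which compactifies $T$
to a del Pezzo surface $X$ of degree $6$.
The boundary is a hexagon of $(-1)$-curves, and $G$ is transitive on
its sides and on its vertices.
So $[T] \equiv [X]$.

Blow up the identity of $T$.
The fibers through this point of the three geometric conic bundles on
$X$ become disjoint $(-1)$-curves, permuted transitively by $G$.
Contracting them gives a smooth surface $Q$ of degree $8$ with a
$k$-point, and $[X]+\LL \equiv [Q]$.
Each side of the hexagon meets exactly one of the three curves, and
adjacent sides meet different ones.
Hence adjacent sides become curves of self-intersection $0$ meeting
once.
So $Q$ is a form of $\PP^1 \times \PP^1$ whose rulings are interchanged
by $G$.
Having a $k$-point, it is $\Res_{k'/k}\PP^1$ for a quadratic subfield
$k' \subseteq E$.
By Lemma~\ref{weil}, $[Q] \equiv \LL^2+1$.
\end{proof}

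\begin{lemma}
\label{dihedral}
If the dihedral group $D$ of order $12$ is a quotient of $G$, then
$2q(q-1)^2 \in \fa(E/k)$.
\end{lemma}

\begin{proof}
We may assume that $G=D$.
Let $\omega$ be a primitive cube root of unity.
Let generators $\rho$ and $\sigma$ of $D$ act on $\Lambda=\Z[\omega]$ as
multiplication by $-\omega$ and as complex conjugation.
Let $T$ and $T'$ be the tori with cocharacter lattices $\Lambda$ and
$\sqrt{-3}\,\Lambda$, and let $k'$ be the fixed field of $\rho$.
The cocharacter lattice of $\Res_{k'/k} T_{k'}$ is $\Lambda^2$, with
$\rho$ acting diagonally and $\sigma(x,y)=(\bar y,\bar x)$.
The map
$$\Lambda \oplus \sqrt{-3}\,\Lambda \longrightarrow \Lambda^2, \qquad
 (x,\sqrt{-3}\,y) \longmapsto (x+\omega y,\; x-\bar\omega y)$$
is $\Z[\omega]$-linear, commutes with $\sigma$, and has determinant
$-\bar\omega-\omega=1$.
Therefore $T \times T' \isom \Res_{k'/k} T_{k'}$.
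Lemmas \ref{weil} and~\ref{hexagon} show that $\fa(E/k)$ contains
$$(q^4-q^2+1)-(q^2-q+1)^2 = 2q(q-1)^2. \qedhere$$
\end{proof}

\begin{lemma}
\label{simplezero}
Let $p$ and $p'$ be distinct primes.
If $(\Z/p)^2 \times (\Z/p')^2$ is a quotient of $G$, then $\fa(E/k)$
contains a polynomial with a simple zero at $q=0$.
\end{lemma}

\begin{proof}
Let $A=(\Z/p)^2$.
Let $\Sigma_0$ be the disjoint union of the $A$-set $A$ and $p$ fixed
points.
Let $\Sigma_1$ be the disjoint union of the $p+1$ quotients of $A$ of
order $p$.
The ring $\Z[1/p][A]$ is the product of $\Z[1/p]$ and $p+1$ cyclotomic
rings.
Each of the modules $\Z[1/p][\Sigma_i]$ contains the first factor $p+1$
times and every other factor once.
So there are equivariant maps $f \colon \Z[\Sigma_0] \to \Z[\Sigma_1]$
and $g \colon \Z[\Sigma_1] \to \Z[\Sigma_0]$ for which $fg$ and $gf$ are
multiplication by a power $m$ of $p$.
Define $\Sigma_i'$, $f'$, $g'$, $m'$ in the same way for $p'$, and
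choose integers with $am+a'm'=1$.
Put
$$\Omega = (\Sigma_0 \times \Sigma_0') \sqcup (\Sigma_1 \times \Sigma_1'),
\qquad
\Omega' = (\Sigma_1 \times \Sigma_0') \sqcup (\Sigma_0 \times \Sigma_1').$$
With $f,g$ acting on the first factors and $f',g'$ on the second, the
matrices
$$\begin{pmatrix} f & -a'g' \\ f' & ag \end{pmatrix}
\qquad\text{and}\qquad
\begin{pmatrix} ag & a'g' \\ -f' & f \end{pmatrix}$$
are mutually inverse isomorphisms between $\Z[\Omega]$ and $\Z[\Omega']$.
In particular $\Omega$ and $\Omega'$ have the same number of orbits.
Let the orbit sizes be $n_i$ and $n_i'$, respectively.
By Lemma~\ref{weil}, the two isomorphic tori have classes congruent to
$\prod(\LL^{n_i}-1)$ and $\prod(\LL^{n_i'}-1)$.
Now $\Omega$ has $pp'$ fixed points and $\Omega'$ has none, so
$\fa(E/k)$ contains
$$\prod (1-q^{n_i'}) - \prod (1-q^{n_i})
  = pp'q + (\text{terms of higher degree}). \qedhere$$
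\end{proof}

\begin{proof}[Proof of Proposition~\ref{relation}]
Choose distinct primes $p,p' > \max(d,3)$.
Let $G_p$ be the subgroup of the wreath product $D^p \rtimes \Z/p$
generated by the elements of order $p$.
It contains the cyclic shift and its conjugates, hence also
$(x,x^{-1},1,\dots,1)$ for every $x \in D$.
So $G_p \cap D^p$ is a subgroup of index $p$ in $G_p$ that surjects
onto $D$.
Let
$$G = G_p \times \Z/p \times G_{p'} \times \Z/p'.$$
Being generated by elements of orders $p$ and $p'$, this group acts
trivially on every set of size at most $d$.

The Sylow $3$-subgroup of $G$ is normal and abelian.
The quotient by it has a normal abelian Sylow $2$-subgroup, and the
quotient by that is $(\Z/p)^2 \times (\Z/p')^2$.
Both extensions split, by the Schur--Zassenhaus theorem.
Over a Hilbertian field, every finite split embedding problem with
abelian kernel has a proper solution~\cite[Section~16.4]{fried-jarden}.
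Hence $G = \Gal(E/k)$ for some $E$, and $E/k$ is $d$-large.

By Lemmas \ref{weil} and~\ref{dihedral}, the ideal $\fa(E/k)$ contains
$2q^p(q^p-1)^2$ and $2q^{p'}(q^{p'}-1)^2$.
By Lemma~\ref{simplezero}, it also contains a polynomial not divisible
by $q^2$.
The greatest common divisor of these three in $\Q[q]$ divides
$q(q-1)^2$.
Thus $m\LL(\LL-1)^2 \in I(E/k)$ for some integer $m \ge 1$.

Burnside's table of marks is invertible over $\Q$.
So there are $G$-sets $S$ and $S'$ that have the same number of
$H$-fixed points for each proper subgroup $H$, but not for $H=G$.
They are isomorphic as $H$-sets for each proper subgroup $H$.
Consequently $S \times V \isom S' \times V$ for each of the varieties
$V$ generating $I(E/k)$, and $[S]-[S']$ annihilates $I(E/k)$.
Since $G$ is not cyclic, $S$ and $S'$ have the same permutation
character, and hence the same number of orbits.
To finish, replace each of $S$ and $S'$ by $m$ copies of itself.
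\end{proof}

\begin{rem}
It is well known that nonisomorphic $G$-sets can have isomorphic
permutation lattices.
An example for the group $D$ appears in~\cite{hoshi-yamasaki}.
\end{rem}

\section{Counting divisors}
\label{counting}

Fix a finite Galois extension $E/k$.
For a field $M \supseteq k$, let $\nu(M)=0$ if $M \otimes_k E$ is a
field, and let $\nu(M)=1$ otherwise.
We apply $\nu$ to an integral variety through its function field, and
to a valuation through its residue field.
The value of $\nu$ does not change under a regular field extension.
If $E/k$ is $d$-large and $\nu(M)=0$, then $\nu(M')=0$ whenever
$[M':M] \le d$, because $\Gal(M'E/M')$ has index at most $d$ in
$\Gal(E/k)$.

Let $F \supseteq k$, and let $M/F$ be finitely generated.
A {\em model} of $M/F$ is a normal projective integral $F$-variety $X$
with function field $M$.
Let $\Div(X)$ be the set of its prime divisors, regarded as valuations
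of $M$.
For two models these sets differ in finitely many elements, so we may
define the {\em index}
$$[X':X] := \sum_{w \in \Div(X')-\Div(X)} \nu(w)
        \;-\; \sum_{w \in \Div(X)-\Div(X')} \nu(w).$$
An automorphism $\phi$ of $M/F$ carries $X$ to another model $\phi X$.
The integer $[\phi X:X]$ is independent of $X$ and additive in $\phi$.
Theorem~\ref{cancel} asserts that it vanishes.

We extend the index to fibered situations.
This is bookkeeping of the same kind as the splitting of $c(\phi)$ into
horizontal and vertical parts in~\cite{lin-shinder2}.
Suppose that $M/F$ is regular.
A {\em tower} $\bX=(X_1,\dots,X_s)$ of $M/F$ consists of a chain of
regular extensions $F=F_0 \subseteq \dots \subseteq F_s=M$ and a model
$X_i$ of each $F_i/F_{i-1}$.
Let $\Div(\bX)$ be the disjoint union of the sets $\Div(X_i)$.
A valuation of $M$ {\em lies over} $v \in \Div(X_i)$ if its restriction
to $F_i$ is equivalent to $v$.
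It lies over at most one element of $\Div(\bX)$.

\begin{lemma}
\label{cofinite}
Let $X$ be a model and $\bX$ a tower of $M/F$.
There are finite sets $A \subseteq \Div(X)$ and $B \subseteq \Div(\bX)$
such that lying over defines a bijection
$\Div(X)-A \to \Div(\bX)-B$ preserving $\nu$.
\end{lemma}

\begin{proof}
Choose models $\mathcal X_i$ of $F_i/F$ with morphisms
$\mathcal X_i \to \mathcal X_{i-1}$ whose generic fibers are the $X_i$.
We may assume that $X=\mathcal X_s$.
Over a dense open subset $U \subseteq \mathcal X_{i-1}$, the morphism is
flat with geometrically integral fibers.
So, with finitely many exceptions, the prime divisors of $\mathcal X_i$
are those of $X_i$ and the preimages of those of $U$.
For the latter, the extension of residue fields is regular.
Now use induction on $i$.
\end{proof}

Define $[X:\bX] := \sum_{w \in A}\nu(w) - \sum_{v \in B}\nu(v)$, which
is independent of $A$ and $B$.
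For two towers, define $[\bX':\bX] := [X:\bX]-[X:\bX']$, which is
independent of $X$.
Restriction of valuations is transitive, so the bijections of
Lemma~\ref{cofinite} are compatible with subdividing one step of a
tower.
It follows that if $\bU$ and $\bU'$ are towers of the same intermediate
extension, then
\begin{equation}
\label{splice}
[(\bT,\bU',\bY):(\bT,\bU,\bY)] = [\bU':\bU].
\end{equation}

\section{Towers of Fano varieties}
\label{fano}

A {\em Fano tower} is a tower in which each $X_i$ has positive
dimension, canonical singularities, and ample anticanonical divisor.
The empty tower is a Fano tower of $F/F$.

\begin{proposition}
\label{towers}
For every $n$ there is a $d$ with the following property.
Suppose that $E/k$ is $d$-large and $\nu(F)=0$.
Let $M$ be the function field of a geometrically rationally connected
$F$-variety of dimension at most $n$.
Then $M/F$ has a Fano tower, and any two of its Fano towers have
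index $0$.
\end{proposition}

We will pass from one tower to the other by moving an adjoint divisor
along the boundary of the pseudoeffective cone.
This is how Hacon and McKernan~\cite{hacon-mckernan} establish the
Sarkisov program; we keep only canonically defined objects, so that
they descend to $F$.
Each wall crossing involves a bounded number of geometric divisors over
a suitable subfield, and $\nu$ vanishes on these.
Boundedness of Fano varieties was applied to Sarkisov links, for a
different purpose, in~\cite{blz}.

\subsection*{Boundedness}
In this paragraph the ground field is algebraically closed, and
$0<\epsilon<1$.
Call a normal projective variety $V$ {\em $\epsilon$-Fano} if there is
a $\Q$-divisor $\Delta \ge 0$ such that $-(K_V+\Delta)$ is ample and all
log discrepancies of $(V,\Delta)$ exceed $\epsilon$.
The last condition survives small perturbations of $\Delta$.
So instead of ampleness it suffices that $-(K_V+\Delta)$ be nef and big,
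or that $K_V+\Delta \sim_\Q 0$ with $\Delta$ big
(compare~\cite[Section~2]{prokhorov-shokurov}).
Let $V$ be $\epsilon$-Fano of dimension at most $n$.
We need four facts.

\begin{enumerate}
\item[(a)] {\em Any model $Z$ with $\Div(Z) \subseteq \Div(V)$ is
$\epsilon$-Fano.}
Indeed, pushing forward a big $\Delta$ with $K_V+\Delta \sim_\Q 0$ does
not change log discrepancies.

\item[(b)] {\em There is a birational morphism onto $V$ from a
$\Q$-factorial terminal $\epsilon$-Fano variety.}
Extract the exceptional divisors of log discrepancy at most $1$,
using~\cite[Corollary~1.4.3]{bchm}.

\item[(c)] {\em The rank of $\Cl(V)$ is bounded in terms of $n$ and
$\epsilon$.}
By~\cite[Theorem~1.1]{birkar-bab}, the varieties $V$ form a bounded
family.
So they have resolutions of bounded Picard number, and these are
rationally connected.

\item[(d)] {\em There is a $\delta=\delta(n,\epsilon)>0$ such that the
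target of any contraction $f \colon V \to T$ is $\delta$-Fano.}
Here a contraction is a morphism of normal projective varieties with
$f_*\mathcal O_V=\mathcal O_T$.
\end{enumerate}

To see (d), take a small ample $\Q$-divisor $A$ on $T$.
There is a big $B \ge 0$ with $(V,B)$ $\epsilon$-lc and
$K_V+B \sim_\Q -f^*A$.
By~\cite[Theorem~1.1]{birkar-fibrations}, if $(V,B)$ is $\epsilon$-lc,
$K_V+B \sim_\Q 0$ over $T$, and $-K_V$ is big over $T$, then the
generalized pair $(T,B_T+M_T)$ given by the canonical bundle formula is
generalized $2\delta$-lc, for some $\delta>0$ depending only on $n$ and
$\epsilon$.
On a high resolution of $T$, the moduli part plus the pullback of $A/2$
is nef and big.
Replacing this sum by a suitable effective divisor in its class gives a
pair $(T,\Theta)$ with log discrepancies greater than $\delta$ and
$K_T+\Theta \sim_\Q -A/2$.

From now on, a bar denotes the extension of scalars $\otimes_F \ol F$.

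\begin{lemma}
\label{step}
For all $n$ and $\epsilon$ there is a $d$ with the following property.
Suppose that $E/k$ is $d$-large and $\nu(F)=0$.
Let $X$ be a model, and $(T,Y)$ a tower, of a regular extension $M/F$
of transcendence degree at most $n$.
Suppose that $\ol M/\ol F$ has models $V$ and $Z$ such that $V$ is
$\epsilon$-Fano, the rational map $Z \dashrightarrow \ol T$ is a
morphism, and
$$\Div(\ol X) \subseteq \Div(V), \qquad
  \Div(\ol Y) \subseteq \Div(Z) \subseteq \Div(V).$$
Then $\ol T$ is $\delta(n,\epsilon)$-Fano, and $[X:(T,Y)]=0$.
\end{lemma}

\begin{proof}
The first claim follows from (a) and (d).

Let $r$ be the bound in (c).
It also bounds the ranks of the class groups of $Z$ and of the generic
fiber $Z_\eta$ of $Z \to \ol T$, since these are quotients of $\Cl(V)$.
A function without zeros or poles on a model is constant.
So if a birational map of models extracts no divisor, the divisors that
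it contracts are independent in the class group.
Hence each of the sets
$$\Div(V)-\Div(\ol X), \qquad \Div(V)-\Div(Z), \qquad
  \Div(Z_\eta)-\Div(\ol Y)$$
has at most $r$ elements.

Over each prime divisor of $\ol T$, select one prime divisor of $Z$.
The remaining vertical prime divisors of $Z$ are independent in
$\Cl(Z)$: a function whose divisor is supported on them comes from
$\ol T$, and has no zeros or poles there.
So there are at most $r$ of them.
Let $\mathcal S$ consist of the selected divisors and $\Div(\ol Y)$.
Lying over is a bijection from $\mathcal S$ to
$\Div(\ol T) \sqcup \Div(\ol Y)$, and we have shown that
$$\#(\Div(\ol X)-\mathcal S) \le 3r, \qquad
  \#(\mathcal S-\Div(\ol X)) \le r.$$

Let $B$ be the set of $v \in \Div(\ol T) \sqcup \Div(\ol Y)$ for which
the number of elements of $\Div(\ol X)$ over $v$ is not $1$.
Let $A$ be the set of elements of $\Div(\ol X)$ that lie over an element
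of $B$ or over nothing.
Then $\#B \le 4r$ and $\#A \le 7r$.
These two sets are stable under $\Gal(\ol F/F)$, and lying over is an
equivariant bijection between their complements.

The Galois orbits are the elements of $\Div(X)$ and of
$\Div(T) \sqcup \Div(Y)$.
As a Galois set, an orbit is the spectrum of the algebraic closure of
$F$ in the residue field, so it determines $\nu$.
Thus $[X:(T,Y)]$ is a signed sum of the values of $\nu$ on the orbits in
$A$ and $B$.
All of these values vanish if $d \ge 7r$.
\end{proof}

\subsection*{Adjoint fibrations}
Let $X$ be a smooth model of $M/F$ such that $\ol X$ is rationally
connected of positive dimension.
Then $K_X$ is not pseudoeffective.
We use the following consequence of
\cite[Theorem~1.2 and Corollaries 1.1.5 and~3.9.2]{bchm}.

\begin{enumerate}
\item[(e)] Let $H$ range over a rational polytope of big and nef
divisors on $\ol X$.
The $H$ for which $K_X+H$ is pseudoeffective form a rational polytope,
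and for each of them $K_X+H$ has a log terminal model
$\ol X \dashrightarrow Z$.
Only finitely many such $Z$ occur.
For each, the set $\mathcal W_Z$ of those $H$ for which $Z$ is a weak
log canonical model of $K_X+H$ is a rational polytope.
For rational $H \in \mathcal W_Z$, the pushforward of $K_X+H$ to $Z$ is
semiample and has the same section ring.
\end{enumerate}

(To put this in the form of \cite{bchm}, write the vertices, up to
$\Q$-linear equivalence, as klt boundaries containing a common general
ample $\Q$-divisor.)

Call a $\Q$-divisor $H$ on $X$ {\em critical} if it is big and
semiample, and $K_X+H$ is pseudoeffective but not big.
By (e), every big and semiample $\Q$-divisor has a critical multiple.
We attach to a critical $H$ a tower $(T_H,Y_H)$.
The construction is familiar from work on Manin's conjecture;
see~\cite{ltt}.

Let $T_H$ be $\Proj$ of the section ring of $K_X+H$, and let
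$F_H \subseteq M$ be its function field.
Then $\dim T_H<\dim X$.
A log terminal model $Z_H$ of $K_X+H$ over $\ol F$ has a contraction to
$\ol T_H$.
The divisors contracted by $\ol X \dashrightarrow Z_H$ are exactly those
in the stable base locus of $K_X+H$.
So the set $\Div(Z_H)$ is independent of choices and Galois stable,
although $Z_H$ itself need not descend to $F$.

Let $B \sim_\Q H$ be $1/m$ times a general member of $|mH|$, where
$m \ge 3$ is sufficiently divisible.
The pair $(\ol X,B)$ is terminal and no component of $B$ is contracted,
so the induced pair on $Z_H$ is terminal too.
On the generic fiber $Z_\eta$ of $Z_H \to \ol T_H$ we have
$K_{Z_\eta}+B_\eta \sim_\Q 0$ with $B_\eta$ big.
In particular the geometric generic fiber is $\frac12$-Fano.
By~\cite[Corollary~1.3.2]{bchm}, the anticanonical ring of $Z_\eta$ is
finitely generated.
This ring depends only on $\Div(Z_\eta)$, so it is Galois stable, and
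its $\Proj$ descends to a model $Y_H$ of $M/F_H$.

The map $Z_\eta \dashrightarrow \ol Y_H$ extracts no divisor, and it is
crepant for $K_{Z_\eta}+B_\eta$.
Since it does not depend on $B$, and $B$ is general, it contracts no
component of $B_\eta$.
Therefore $Y_H$ is a Fano variety with canonical singularities.

\begin{lemma}
\label{boundedmodel}
For all $n$ and $\epsilon$ there is a $d$ with the following property.
Suppose that $E/k$ is $d$-large and $\nu(F)=0$.
If $U$ is a model of a regular extension $M/F$, and $\ol U$ is
$\epsilon$-Fano of dimension at most $n$, then $M/F$ has a Fano tower
$\bU$ with $[U:\bU]=0$.
\end{lemma}

\begin{proof}
We use induction on $n$, and may assume that $\dim U>0$.
Take $V \to \ol U$ as in (b).
By resolving the join of the Galois conjugates of $V$, we find a smooth
model $X \to U$ over $F$ such that $\ol X$ dominates $V$.
Let $H$ be the critical multiple of the pullback of an ample divisor on
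$U$.
Because $V$ is terminal and $H$ comes from $V$, every exceptional
divisor of $\ol X \to V$ lies in the stable base locus of $K_X+H$.
Thus $\Div(Z_H) \subseteq \Div(V)$.
By Lemma~\ref{step}, $[U:(T_H,Y_H)]=0$ and $\ol T_H$ is
$\delta(n,\epsilon)$-Fano.
Apply the inductive hypothesis to $T_H$, and use~\eqref{splice}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{towers}]
Again we use induction on $n$, and we may assume that $M \ne F$.
A Fano tower of $F_H/F$ followed by $Y_H$ is a Fano tower of $M/F$.
By the inductive hypothesis and~\eqref{splice}, two Fano towers with the
same last step have index $0$.
Call two last steps {\em equivalent} if the Fano towers ending in them
have index $0$.
We must show that any two are equivalent.

First we check that each last step $Y$ has the form $Y_H$, on every
sufficiently high smooth model $X$.
Say $Y$ is a model of $M/F_1$, and let $T$ be a smooth model of $F_1/F$
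with an ample divisor $A_T$.
Normalizing the closure of a plurianticanonical embedding of $Y$ gives
a model $\mathcal Y \to T$ with generic fiber $Y$, and an ample
$\Q$-divisor $A$ on $\mathcal Y$ restricting to $-K_Y$.
Let $X$ be any smooth model dominating $\mathcal Y$, and let $H$ be the
pullback of $A+mA_T$.
On the generic fiber of $X \to T$, the divisor $K_X+H$ is $\Q$-linearly
equivalent to the discrepancy divisor over $Y$, which is effective and
exceptional.
So, for large $m$, it is $\Q$-linearly equivalent on $X$ to the pullback
of $A_T$ plus an effective divisor, and it has Iitaka dimension $0$ on
the generic fiber.
Hence $H$ is critical and $F_H=F_1$.
The horizontal divisors in the stable base locus are those of positive
discrepancy over $Y$.
The other exceptional divisors have discrepancy $0$ and impose no
condition on anticanonical sections.
Thus $Y_H=Y$.

It now suffices to compare $Y_{H_0}$ and $Y_{H_1}$, for critical
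divisors $H_0$ and $H_1$ on a single $X$.
Apply (e) to the divisors $xH_0+yH_1$ with $x,y \ge 0$ and
$c \le x+y \le 2$.
Here $c>0$ is rational, and so small that no adjoint divisor on the edge
$x+y=c$ is pseudoeffective.
The points at which the adjoint divisor is pseudoeffective but not big
form a polygonal path from $H_0$ to $H_1$ with rational vertices.
Subdivide it at rational points so that each $\mathcal W_Z$ that meets
the interior of a segment contains the whole segment.
Let $H$ be the midpoint of a segment, and let $H'$ be one of its
endpoints.
It is enough to show that $Y_H$ and $Y_{H'}$ are equivalent.

On $Z_H$, the adjoint divisors of both endpoints are semiample, and
that of $H$ is their average.
This has two consequences.
Every curve contracted by $Z_H \to \ol T_H$ is contracted by
$Z_H \to \ol T_{H'}$, so there is a contraction $T_H \to T_{H'}$.
Also, no divisor of $Z_H$ lies in the stable base locus of $K_X+H'$, so
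$\Div(Z_H) \subseteq \Div(Z_{H'})$.

Put $F'=F_{H'}$.
Since $F'/F$ is regular, $\nu(F')=0$.
Let $U$ be the generic fiber of $T_H \to T_{H'}$.
Apply Lemma~\ref{step} over $F'$, with $\epsilon=\frac12$, to the model
$Y_{H'}$ and the tower $(U,Y_H)$.
For $V$ and $Z$ take the geometric generic fibers of $Z_{H'}$ and $Z_H$
over $\ol T_{H'}$.
We find that $[Y_{H'}:(U,Y_H)]=0$, and that $U$ is geometrically
$\delta(n,\frac12)$-Fano.
Lemma~\ref{boundedmodel} gives a Fano tower $\bU$ of $F_H/F'$ with
$[U:\bU]=0$.
If $\bT$ is a Fano tower of $F'/F$, then by~\eqref{splice} the Fano
towers $(\bT,Y_{H'})$ and $(\bT,\bU,Y_H)$ have index $0$.
Every lower bound that we have imposed on $d$ depends only on $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cancel}]
Take $d$ from Proposition~\ref{towers}.
Let $M$ be the function field, let $F$ be the algebraic closure of $k$
in $M$, and let $X$ be a smooth model.
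Replacing $\phi$ by a power, we may assume that it is the identity on
$F$.
If $\nu(F)=1$, then $\nu=1$ on every divisor, so $[\phi X:X]$ is the
difference of the Picard numbers of two isomorphic varieties, which
is $0$.

Suppose that $\nu(F)=0$.
Let $F_1 \subseteq M$ be the function field of the maximal rationally
connected quotient of $X$; it is preserved by $\phi$.
Let $T$ be a smooth model of $F_1/F$, and let $\bY$ be a Fano tower of
$M/F_1$.
By~\eqref{splice},
$$[\phi X:X] = [(\phi T,\phi\bY):(T,\bY)] = [\phi T:T]+[\phi\bY:\bY].$$
The last term is $0$, by Proposition~\ref{towers} over $F_1$.

The variety $T$ is not uniruled~\cite{ghs}, so $K_T$ is
pseudoeffective~\cite{bdpp}.
Consider the negative part of its divisorial Zariski
decomposition~\cite[Chapter~III]{nakayama}.
For a birational morphism $T' \to T$ of smooth models, the negative part
of $K_{T'}$ contains all exceptional divisors and pushes forward to
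that of $K_T$.
So the prime divisors outside the negative part form a cofinite subset
$\mathcal D \subseteq \Div(T)$ that is the same for all smooth models.
Then $\phi$ maps $\Div(T)-\mathcal D$ bijectively to
$\Div(\phi T)-\mathcal D$, preserving $\nu$.
Hence $[\phi T:T]=0$.
\end{proof}

\section{Invariants in bounded dimension}
\label{invariants}

For a finite \'etale $k$-scheme $S$, let $\nu(S)$ be the sum of the
values of $\nu$ on its points.

\begin{lemma}
\label{beta}
Suppose that $E/k$ is $d$-large, where $d$ is given by
Theorem~\ref{cancel} for $n=N+1$.
Then there is a homomorphism $\beta \colon K_0(\V_k^{\le N}) \to \Z$
such that, for every finite \'etale $k$-scheme $S$,
$$\beta([S \times \Aff^1])=\nu(S), \qquad
  \beta([S \times \Aff^j])=0 \quad (2 \le j \le N).$$
\end{lemma}

\begin{proof}
Fix one model $W_0$ in each birational class of dimension $N+1$.
For a smooth proper integral variety $W$ in that class, put
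$b(W)=[W:W_0]$; the formula for the index does not need $W$ to be
projective.
By Theorem~\ref{cancel}, it does not matter which birational map is used
to identify the function fields.
For $X$ smooth, proper and integral of dimension at most $N$, put
$$\beta(X) := b(X \times \PP^{N+1-\dim X}).$$

We claim that if $P \to Z$ is a Zariski locally trivial $\PP^a$-bundle
of such varieties, with $a \ge 1$, then
\begin{equation}
\label{bundle}
\beta(P)-\beta(Z)=\nu(Z).
\end{equation}
Trivialize $P$ over a dense open subset of $Z$.
Outside it, both $P$ and $Z \times \PP^a$ have one prime divisor over
each prime divisor of $Z$, and the values of $\nu$ agree.
So we may assume that $P=Z \times \PP^a$.
Let $e=N+1-\dim P \ge 1$.
The complement of $Z \times \Gm^{a+e}$ has $a+e+2$ components in
$Z \times \PP^a \times \PP^e$, and $a+e+1$ components in
$Z \times \PP^{a+e}$.
On each of them $\nu$ takes the value $\nu(Z)$.
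This proves~\eqref{bundle}.

Bittner's presentation~\cite{bittner} holds in bounded
dimension~\cite[Theorem~2.4.2]{nicaise-ottem}.
That is, $K_0(\V_k^{\le N})$ is generated by the smooth proper integral
varieties of dimension at most $N$, subject to the relations
$[\widetilde X]-[X]=[P]-[Z]$.
Here $\widetilde X$ is the blowup of $X$ along a smooth integral $Z$ of
codimension at least $2$, and $P$ is the exceptional divisor.
By the definition of the index,
$\beta(\widetilde X)-\beta(X)=\nu(P)=\nu(Z)$.
Comparing with~\eqref{bundle}, we see that $\beta$ respects the
relations.

Finally, \eqref{bundle} gives $\beta(S \times \PP^j)=\beta(S)+\nu(S)$
for $1 \le j \le N$.
Take successive differences.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $d$ as in Lemma~\ref{beta}, and then $E$, $S$, $S'$ as in
Proposition~\ref{relation}.
That proposition says that $[X]=[X']$ in $K_0(\V_k)$.
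In $K_0(\V_k^{\le N})$ we have
$$[X]=[S \times \Aff^3]-2[S \times \Aff^2]+[S \times \Aff^1],$$
and likewise for $X'$, so $\beta([X]-[X'])=\nu(S)-\nu(S')$.
Since $E$ splits $S$, the integer $\nu(S)$ is the number of orbits of
$S$ minus the number of fixed points, and the same holds for $S'$.
Therefore $\nu(S) \ne \nu(S')$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{spectral}]
The $j$th stage of Zakharevich's filtration is a connective spectrum
with $\pi_0=K_0(\V_k^{\le j})$.
Hence $E^r_{0,j}$ is the quotient of the images of $K_0(\V_k^{\le j})$
and $K_0(\V_k^{\le j-1})$ in $K_0(\V_k^{\le j+r-1})$.
Given $N$, take $X$ and $X'$ as in Theorem~\ref{main}, and let $n>N$ be
minimal such that $[X]=[X']$ in $K_0(\V_k^{\le n})$.
Let $j \le 3$ be minimal such that the nonzero element $[X]-[X']$ of
$K_0(\V_k^{\le n-1})$ comes from $K_0(\V_k^{\le j})$.
It gives a nonzero element of $E^{n-j}_{0,j}$ that vanishes on the next
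page.
So $d_{n-j} \ne 0$, and $n-j>N-3$.
\end{proof}

\begin{rem}
At the cost of one dimension, the examples can be made smooth,
projective and rational.
Blowing up a point of $\PP^4$ adds $\LL+\LL^2+\LL^3$ to its class, and
blowing up a line adds $\LL+2\LL^2+\LL^3$.
Four times the first minus three times the second is $\LL(\LL-1)^2$.
Let $Y$ be the blowup of $\PP^4$ along four copies of $S$ and three
copies of $S' \times \PP^1$, embedded as disjoint points and lines;
this is possible because $k$ is infinite.
Define $Y'$ by interchanging $S$ and $S'$.
Then $[Y]-[Y']=[X]-[X']$ in $K_0(\V_k^{\le 4})$.
So for $N \ge 4$ the fourfolds $Y$ and $Y'$ have the same class in
$K_0(\V_k)$, but not in $K_0(\V_k^{\le N})$.
\end{rem}

\end{document}
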